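\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newtheorem*{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dof}{Definition}[section]

\begin{document}
\title[The real 16-square problem]{Solution of the real 16-square problem and
rigidity of families of quaternion products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a product of two sums of 16 squares is not a sum of fewer than
32 squares of real bilinear forms. This value was conjectured by Adem. It was
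known for integer coefficients, while for real coefficients the known lower
bound was 29. The result fails over $\C$.

The proof studies the complex base points of the Hopf map of a formula with 31
squares. Clifford modules and the rigidity of quaternionic submanifolds of
Grassmannians show that few base points are singular. The formula then extends
to one of size $[16,31,32]$, which does not exist.
\end{abstract}
\maketitle

\section*{Introduction}
The multiplication of octonions expresses a product of two sums of 8 squares as
a sum of 8 squares of bilinear forms. By the theorem of Hurwitz there is no
such identity for 16 squares. If $x=(x_1,x_2)$ and $y=(y_1,y_2)$ are pairs of
octonions, then $|x|^2|y|^2=\sum|x_iy_j|^2$ is an identity with 32 squares. The
16-square problem asks whether fewer squares suffice.

\begin{dof}
A {\bf composition} of {\bf size} $[r,s,N]$ is a bilinear map
$X\times Y\to K$, $(x,y)\mapsto xy$, of Euclidean spaces of dimensions $r$, $s$
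and $N$ such that $|xy|=|x||y|$.
\end{dof}

Adem \cite[Problem 8.6]{A} conjectured in 1975 that $N\ge32$ if $r=s=16$. Yiu
\cite{Y2} proved this for integer coefficients. For real coefficients the best
bound known to us is $N\ge29$, due to Lam and Yiu \cite{L-Y}. The history of
the problem is given in \cite[Ch.\ 13 and 15]{S}. Our goal is the following
result.

\begin{mainthm}
There is no composition of size $[16,16,31]$.
\end{mainthm}

Positivity is essential here. For columns $x,y\in\HH^b$ put $h=x^*y$ and
$A=xy^*+yx^*$, and let $A_0$ be the trace free part of $A$. Since
$|A|^2=2|x|^2|y|^2+2\,\mathrm{Re}(h^2)$ and $\mathrm{tr}A=2\,\mathrm{Re}\,h$, we have
\[ |x|^2|y|^2=\tfrac12|A_0|^2+|\mathrm{Im}\,h|^2-(1-\tfrac2b)(\mathrm{Re}\,h)^2 .\]
For $b=4$ the right side has $27+3$ positive squares and one negative square.
So a formula of size $[16,16,31]$ does exist over $\C$. For $b=3$ we get the
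size $[12,12,18]$ found by Zhang and Zhu \cite{Z-Z}.

We use the wells and hidden maps of Lam \cite{L2} and Yiu \cite{Y1}. The
Hurwitz--Radon condition on generic wells goes back to this work, see also
\cite{L-Y}. Clifford modules arise in a similar way for degenerate secant
varieties \cite{La}. The main part of the paper is a bound for the dimension of
the set of singular base points of the Hopf map (Theorem \ref{singThm}). A set
which is too large produces either a large octonionic subcomposition or a large
family of copies of the quaternion product. Sections 2 and 3 exclude these. In
the last section the bound is used to construct a linear square root of a
matrix of quadratic forms, and this gives the contradiction.

We quote the following results.
\begin{itemize}
\item[(A)] Let $r\circ s$ be the least $N$ such that $(a+b)^N=0$ in
$\mathbb F_2[a,b]/(a^r,b^s)$. Every composition has $N\ge r\circ s$ (Hopf,
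Stiefel, see \cite[Ch.\ 12]{S}). Here $f\circ f$ is the least power of 2 which
is $\ge f$, and $5\circ12=6\circ11=8\circ12=16$.
\item[(B)] There is no composition of size $[10,11,16]$, and not even a
nonsingular bilinear map of this size (\cite{L1}, \cite[Ch.\ 12]{S}).
\item[(C)] There is no composition of size $[16,16,28]$ \cite{L-Y}.
\item[(D)] A quaternionic submanifold of a quaternionic K\"ahler manifold is
totally geodesic \cite{G}. A connected one in $\HH P^n$ is open in a projective
subspace. A connected one of dimension $\ge20$ in $Gr_4(\R^{16})$ is open in
$Gr_4(\R^r)$, $r\ge9$, or in $Gr_2(\C^a)$, $a\ge7$, for a Euclidean or
Hermitian subspace of $\R^{16}$ \cite{T}.
\end{itemize}

We also use standard facts on spinors \cite{H}, and their invariant bilinear
forms \cite{A-C}. The dimension $\delta(k)$ of an irreducible module of the even
Clifford algebra $C\!\ell^0_k$ is given in the table.

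\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|}\hline
$k$&1&2&3, 4&5, 6, 7, 8&9&$\ge10$\\\hline\hline
$\delta(k)$&1&2&4&8&16&$\ge32$\\\hline
\end{tabular}
\end{center}

\noindent
For $k=7,8$ an irreducible module $S$ has Schur algebra $\R$. The kernel of an
isotropic vector in $S_\C$ is maximal isotropic. The isotropic vectors which
kill a given isotropic spinor form a projective space of dimension $k-5$, and
they determine the spinor up to scale.

Scalar products are extended complex bilinearly. All families are
semialgebraic, and {\bf generic} means outside a nowhere dense semialgebraic
subset. We always work near a generic point, where the family is smooth and all
ranks are constant.

\tableofcontents

\section{Wells, base points and Clifford modules}
\subsection{The Hopf map and hidden compositions}
Consider a composition of size $[r,s,N]$. For subspaces $X'\subset X$ and
$Y'\subset Y$ we denote by $X'Y'$ the span of their products. For $z\in K$ put
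$b_z(x,y)=\la z,xy\ra$. Polarization gives
\begin{equation}\label{pol}
\la xy,x'y'\ra+\la xy',x'y\ra=2\la x,x'\ra\la y,y'\ra .
\end{equation}
This implies the {\bf exchange rule}: if $xy=x'y'$ for unit vectors with
$x\perp x'$, then $xy'=-x'y$.

Put $V=X\oplus Y$ and $m=r+s$. Let $E=K\oplus\R^2$ carry the Lorentz form
$|z|^2-\alpha\beta$. The {\bf Hopf map} $F(x,y)=(xy,|x|^2,|y|^2)$ takes values
in the light cone. Let $B$ be the symmetric bilinear map with $B(u,u)=F(u)$,
and put $S_e=\la e,B(\cdot,\cdot)\ra$ for $e\in E$. From $\la F,F\ra=0$ we get
\begin{equation}\label{null}
\la F(u),B(u,u')\ra=0,\qquad 2\la B(u,u'),B(u,u')\ra=-\la F(u),F(u')\ra .
\end{equation}

Let $q\ne0$ be a value of $F$, considered up to scale. The form $S_q$ is
negative semidefinite. Its kernel is the {\bf well} $W=\{w\,|\,F(w)\in\R q\}$.
Put $k=\dim W$. By (\ref{null}) the product $w*u=2B(w,u)$ defines the
{\bf hidden composition}
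\[ W\times V/W\to q^\perp/\R q \]
of size $[k,m-k,N]$.

We call $q$ {\bf proper} if $\alpha\beta\ne0$. After a rescaling
$(x,y)\mapsto(x,\lambda y)$ we may then assume $q=(\zeta,1,1)$. The well consists
of the pairs of singular vectors of $b_\zeta$ for its largest singular value 1.
The projections of a subspace $W'\subset W$ are denoted by $X_{W'}$ and
$Y_{W'}$. We identify $q^\perp/\R q$ with $K$ by
$(z,\alpha,\beta)\mapsto z-\alpha\zeta$, so that $(x,y)*(0,y')=xy'$.
Interchanging $X$ and $Y$ changes this identification by the reflection in
$\zeta$. This reflection preserves every subspace which contains $\zeta$ or is
orthogonal to it.

\begin{dof}
A {\bf base point} is a point $v=(p,p')$ of $P(V_\C)$ with $F(v)=0$. It is
{\bf proper} if $p,p'\ne0$. Its {\bf normal space} is
$N_v=\{n\in K\,|\,n\perp pY+Xp'\}$, and $\nu(v)=\dim N_v$.
\end{dof}

The base points are the points $v=w+iw'$, where $w,w'$ is an orthonormal pair in
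a well. Those which come from a subspace $W'\subset W$ form a quadric $Q(W')$.
If $(p,p')$ is a base point, then so is $(p,\lambda p')$, $\lambda\in\C^*$. By
(\ref{null}) the space $L_v=B(v,V_\C)$ is isotropic, so
$L_v\cap\bar L_v=\C q$. Hence
\begin{equation}\label{nu}
N_v^\perp=w*V+w'*V,\qquad \nu(v)=N+2-2\dim L_v ,
\end{equation}
and $J_v(w*u)=w'*u$ defines an orthogonal complex structure $J_v$ on
$N_v^\perp$.

\begin{dof}
A subspace $T\subset K$ is a {\bf module} for $W'\subset W$ if there is a
subspace $U_T\subset V/W$ such that $T=w*U_T$ for all $0\ne w\in W'$.
\end{dof}

In this case the $J_v$, $v\in Q(W')$, make $T$ a $C\!\ell^0(W')$-module, and $*$
is Clifford multiplication. In particular $\delta(\dim W')$ divides $\dim T$.
Moreover $W'*U_T^\perp\perp T$.

\subsection{Families of wells}
Two facts follow by differentiation. The first is Terracini's principle.
\begin{itemize}
\item[(T1)] The derivative of a family of bilinear forms of constant rank
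vanishes on the product of the left and the right kernel.
\item[(T2)] If $u,u'$ are tangent at $v$ to a manifold of base points, then
$B(v,u)=0$ and $B(u,u')\in L_v$.
\end{itemize}
For a family of subspaces $W'$ of wells, let $\m\subset Hom(W',V/W')$ be its
tangent space. Let $T\subset K$ be the tangent space to the corresponding family
of points $q$.

\begin{lemma}\label{famL}
Assume that open subsets of the quadrics $Q(W')$ fill a complex manifold. Then
$\m w=\m W'$ for generic $w\in W'$, and $T$ is a module for $W'$, where $U_T$ is
the image of $\m W'$.
\end{lemma}
\pf At a generic point $v=w+iw'$ the space $\m v$ is the tangent space of the
manifold modulo $W'_\C$. It is complex, so $\m w=\m w'$. Varying $w$ and $w'$
separately gives $\m w=\m W'$. Differentiating $F(w)\in\R q$ gives
$T=w*\m w$. $\Box$

\begin{prop}\label{genP}
Let $W$ be a generic well and $k=\dim W$. Then $T=W*V$ is a module for $W$ of
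dimension $m-k\le N$. For $n\perp T$ the form $S_n$ on $V/W$ is
$Spin(W)$-invariant. If $N=m-k$, then $N=r\circ s$.
\end{prop}
\pf The wells of least dimension form a smooth family which fills an open subset
of $V$. So $w*V=T$ for all $0\ne w\in W$. For $v=w+iw'$ the space $\m v$ is an
eigenspace of $ww'\in C\!\ell^0(W)$ on $(V/W)_\C$. By (T2) it is isotropic for
$S_n$. This gives the invariance.

If $N=m-k$, a regular fibre of $P(X)\times P(Y)\to P(K)$ is $P(W)$. It is
nonzero in homology modulo 2 and dual to $(a+b)^{N-1}$. Now apply (A). $\Box$

\medskip
We call the composition {\bf surjective} if $N=m-k$. The conditions $k\ge m-N$
and $\delta(k)\,|\,m-k$, together with the last statement, give the following.

\begin{cor}\label{sizeC}
There are no compositions of sizes $[10,16,22]$, $[14,14,24]$ and $[16,31,32]$.
A composition of size $[8,8,12]$ has $k=8$, and hence $\dim XY=8$.
\end{cor}

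\begin{lemma}\label{parL}
Let $N=31$, $W'\subset W$, $\dim W'\ge3$ and $W'*V\ne K$. Then $\nu\ge3$ on
$Q(W')$.
\end{lemma}
\pf By (\ref{nu}), $\nu$ is odd. The set where $\nu=1$ is Zariski open in
$Q(W')$, connected and stable under conjugation. On it $J_v$ is a continuous
family of complex structures on the 30-dimensional space $W'*V$. But $J_v$ and
$J_{\bar v}=-J_v$ have opposite orientations. So the set is empty. $\Box$

\begin{lemma}\label{splitL}
Let $X'Y'\subset L\subset K$ and $\dim Y'\ge3$. Assume
$\dim X'_\C p'=\frac12\dim L$ for generic isotropic $p'\in Y'_\C$. Then there are
quadratic forms $h,h'\ge0$ on $X$ such that for $y\in Y'$ the components of $xy$
in $L$ and $L^\perp$ have squared norms $h(x)|y|^2$ and $h'(x)|y|^2$.
\end{lemma}
\pf By (\ref{pol}) the $L$-component of $xp'$ is orthogonal to the maximal
isotropic space $X'_\C p'$, so it is isotropic. A quadratic form in $y$ which
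vanishes on isotropic vectors is a multiple of $|y|^2$. $\Box$

\section{Singular values and subcompositions}
\subsection{Kernel compositions}
In this subsection $r=s$.

\begin{dof}
Let $X_n$ and $Y_n$ be the kernels of $b_n$, $n\in K$, and $K_n=X_nY_n$. Then
$X_n\times Y_n\to K_n$ is the {\bf kernel composition} of $n$. A composition is
{\bf even} if all singular values of all forms $b_z$ have even multiplicity.
\end{dof}

In an even composition all wells and all $X_n$ have even dimension. Its kernel
compositions are even. Indeed, the singular values of $b_z|X_n\times Y_n$ are
the derivatives of the small singular values of $b_{n+\lambda z}$ at
$\lambda=0$.

The pairs $([x],n)$ with $x\in X_n$ form a vector bundle $\mathcal N$ over
$P(X)$ of total dimension $N-1$. So $b_z$ is nondegenerate for generic $z$.

\begin{prop}\label{specP}
Let $z$ be generic and $\sigma$ a singular value of $b_z$ of multiplicity $\mu$.
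Then $\zeta=xy$ is the same for all pairs of unit singular vectors belonging to
$\sigma$. The kernel composition of $n=z-\sigma\zeta$ is surjective, of size
$[f,f,2f-\mu]$ say, and these pairs span one of its generic wells. The vectors
$n$ form a manifold with normal space $K_n$.
\end{prop}
\pf The multiplicity is locally constant, so $xy$ is the gradient of $\sigma$.
We have $x\in X_n$ and $y\in Y_n$. Hence the fibre of the map $z\mapsto n$ lies
in $n+K_n$. By (T1), $K_n$ is normal to the image of this map, so the fibre has
dimension at least $\dim K_n$. Thus $\sigma\zeta$ fills an open subset of $K_n$.
The well of $\zeta$ in the kernel composition consists exactly of the singular
pairs for $\sigma$. $\Box$

\begin{cor}\label{kerC}
Let $W$ be a generic well of dimension $k$, and let $n\perp W*V$ be generic. The
kernel composition of $n$ is surjective of size $[f,f,2f-k]$ and has $W$ as a
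generic well. Moreover $\delta(k)$ divides $r-f$.
\end{cor}
\pf The vectors $n+\lambda\zeta$ with large $\lambda$ fill an open set, and
$\lambda$ is a singular value with singular pairs $W$. The positive eigenspace
of $S_n$ on $V/W$ has dimension $r-f$ and is $Spin(W)$-invariant. $\Box$

\begin{cor}\label{evenC}
In an even composition of size $[f,f,l]$ with $f\ge4$ and $l\le2f-2$ all wells
have dimension at least $4$.
\end{cor}
\pf Otherwise $k=2$ and $2f-2=f\circ f$, which is impossible for even $f\ge4$.
$\Box$

\subsection{Subcompositions in size $[16,16,31]$}
From now on we assume that a composition $X\times Y\to K$ of size $[16,16,31]$
is given. All statements also hold with $X$ and $Y$ interchanged.

\begin{lemma}\label{subL}
There is no subcomposition $X'\times Y'\to L$ of one of the following kinds.
\begin{itemize}
\item[1)] Its size is $[8,s,16]$ with $s\ge11$, and $\dim X'_\C p'=8$ for generic
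isotropic $p'$.
\item[2)] It is the Clifford multiplication of $X'=\R^7$ on $L=S\oplus S$,
restricted to a subspace $Y'$ whose intersection with the first summand has
dimension $\ge7$ and whose projection to the second has dimension $\ge5$.
\item[3)] It is even of size $[10,10,16]$ and lies in the kernel composition of
a vector $n$ with $b_n\ne0$.
\end{itemize}
\end{lemma}
\pf 1) Lemma \ref{splitL} gives a composition of size
$[\mathrm{rk}\,h',11,15]$, so $\mathrm{rk}\,h'\le5$ by (A). Then
$\ker h'\times Y'\to L$ contradicts (B).

2) For $x\perp X'$ let $E_x:Y'\to L$ be the $L$-component of multiplication by
$x$. A generic isotropic $p\in X'_\C$ kills no vector of a given subspace of
$S_\C$ of dimension $\le3$ which is defined over $\R$. So it has rank 4 on a
given real subspace of dimension $\ge5$. Thus $pY'_\C=\ker p\subset L_\C$, and by
(\ref{pol}) $E_x$ maps $Y'_\C\cap\ker p$ into $\ker p$.

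An isotropic spinor is determined by the vectors which kill it. Therefore both
components of $E_x$ are scalar on $Y'\cap(S\oplus0)$. After we subtract these
scalar maps, $E_x$ factors through the second projection. Vectors of $\ker p$ in
this projection lift to $Y'_\C\cap\ker p$, so the same argument applies again.
Hence the $E_x$ span at most 4 dimensions. The vectors $x\perp X'$ with $E_x=0$
give a composition of size $[5,12,15]$, contrary to (A).

3) First we check the hypothesis of Lemma \ref{splitL}. If it fails, every
2-plane of $Y'$ is killed by a 2-dimensional space of vectors $n'\in L$. These
pairs depend on 18 parameters. So for some even $f\le8$ the vectors $n'$ of
corank $f$ have codimension at most $2f-6$ in $L$. By (T1) their kernel
composition has size $[f,f,l]$ with $l\le2f-6$. By (A) and Corollary
\ref{sizeC}, $f=l=8$. For $0\ne y\in Y'$ orthogonal to $Y'_{n'}$ the space
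$X'_{n'}y$ is orthogonal to $X'_{n'}Y'_{n'}$. Hence $X'_{n'}Y'=L$ and $n'=0$,
a contradiction.

By (B) the form $h$ has rank 10, so $x''Y'\perp L$ for $x''\perp X'$. Similarly
$X'y''\perp L$ for $y''\perp Y'$. For unit vectors these 10-dimensional
subspaces of $L^\perp\cong\R^{15}$ intersect. The exchange rule gives
$x''y''\in L$. Since $n\perp L$, we obtain $b_n=0$. $\Box$

\begin{dof}
A {\bf block} is a pair of $4$-dimensional subspaces $X'\subset X$,
$Y'\subset Y$ with $\dim X'Y'=4$. The proper wells of the composition
$X'\times Y'\to X'Y'$ are called {\bf block wells}.
\end{dof}

\begin{lemma}\label{blockL}
Consider an even surjective composition of size $[f,f,2f-4]$ inside the kernel
composition of a vector $n$ with $b_n\ne0$. Then $f=4$ or $6$, and its generic
wells are block wells.
\end{lemma}
\pf From $2f-4=f\circ f$ we get $f=4,6$ or $10$, and Lemma \ref{subL} excludes
10. Let $f=6$. For generic $z$ the singular values are $|z|$, four times, and a
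double value $\sigma$. So $\sigma^2$ is a semidefinite quadratic form. By
Proposition \ref{specP} and Corollary \ref{evenC} its null space has
codimension 2, and $\sigma=|z|$ on the orthogonal plane $L_0$.

So both factors can be identified with $\C^3$ in such a way that the
$L_0$-component of $xy$ is the Hermitian product. The other component vanishes
for $y\in\C x$, hence it factors through $\wedge^2_\C\C^3$. Thus every complex
plane $\pi$ gives a block $(\pi,\pi)$, and a generic pair $(x,y)$ lies in one of
them. $\Box$

\section{Families of blocks and reduction to even compositions}
\subsection{Quaternionic families}
We identify a block with the quaternion product $(x,y)\mapsto x\cdot y$. The
{\bf inner group} $Sp(1)$ acts on it by $(x,y)\mapsto(x\cdot\bar u,u\cdot y)$. A
tangent vector to a family of blocks is a pair of maps
$\tau:X'\to X'^\perp$, $\tau':Y'\to Y'^\perp$. The products $\tau(x)y$ and
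$x\tau'(y)$ are orthogonal to $X'Y'$. So the multiplication table is constant in
parallel frames of $X'$ and $Y'$, and
\begin{equation}\label{der}
\tau(x)y+x\tau'(y)=\Lambda(x\cdot y)
\end{equation}
for a linear map $\Lambda$.

We call $\hat X\supset X'$ a {\bf right module} over the block if it is a right
$\HH$-module with $xy=(x\cdot y)1$ for $x\in\hat X$, $y\in Y'$. Left modules
$\hat Y\supset Y'$ are defined in the same way. Sums of right modules are right
modules. If $\tau'=0$ in (\ref{der}), then $X'+\tau X'$ is a right module.

\begin{lemma}\label{modL}
Let $\hat X$ be a right module. Then $\hat XY'$ is orthogonal to
$\hat X^\perp Y'$ and to $\hat XY'^\perp$. If $(\tau,\tau')$ lies in an
$Sp(1)$-invariant space of solutions of {\rm(\ref{der})}, then
$\tau X'\perp\hat X$. In particular, $\tau'=0$ then implies $\tau=0$.
\end{lemma}
\pf The first orthogonality holds because $\hat XY'=\hat Xy$ for all
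$0\ne y\in Y'$. For $y\perp Y'$ the $\hat XY'$-component of multiplication by
$y$ is an endomorphism of $\hat X$. By (\ref{pol}) it anticommutes with $i$, $j$
and $ij$, so it vanishes.

Projecting (\ref{der}) to $\hat XY'$ now shows that the $\hat X$-component
$\tau_1$ of $\tau$ is right $\HH$-linear. The same holds for
$x\mapsto\tau_1(x\cdot u)$. As $\HH$ is not commutative, $\tau_1=0$. $\Box$

\begin{prop}\label{rigP}
There is no manifold $\cA$ of blocks of dimension $\ge20$ whose tangent spaces
are invariant under the inner groups.
\end{prop}
\pf By Lemma \ref{modL} the maps from $\cA$ to $Gr_4(X)$ and $Gr_4(Y)$ are
immersions with quaternionic images. The blocks identify the two
$\mathfrak{sp}(1)$-bundles in a parallel way. The curvature of these bundles is
given by the K\"ahler forms, so the two induced metrics agree. The images are
described by (D), and the local isometry between them is induced by a linear
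isometry. So we may assume that the blocks are the pairs $(\pi,\pi)$, with the
inner group acting diagonally, where $\pi$ runs through $Gr_4(\R^r)$ or
$Gr_2(\C^a)$.

In the first case the product vanishes on $\vee^2_0\pi$ and $\wedge^2_+\pi$ for
all $\pi$. These spaces span all trace free tensors, which is absurd.

In the second case we restrict to $\C^7$. By $SU(2)$-invariance on each $\pi$,
the product is the orthogonal sum of the Hermitian product and a term
$\Pi(x\wedge y)$, where $\Pi$ is real linear on $\wedge^2\C^7$. It preserves the
norm of decomposable bivectors. Hence
$|\Pi\xi|^2=|\xi|^2+\mathrm{Re}(\varphi\wedge\xi\wedge\xi)$ for some
$\varphi\in\wedge^3\C^7$. Define the Hermitian form
$\gamma(\xi)=|\varphi\wedge\xi|^2$. Then $\gamma\le1$, and the multiplicity of
its eigenvalue 1 is $\dim_\R\ker\Pi\ge42-29=13$. So
$\mathrm{rk}(1-\gamma)\le8$.

Let $(e_i)$ be a unitary eigenbasis of the form $|x\lrcorner\varphi|^2$, with
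eigenvalues $n_i$. Then $1-\gamma=D-\gamma'$, where $D$ is diagonal with entries
$1-|\varphi|^2+n_i+n_j$, and $\gamma'(\xi)=|\xi\lrcorner\varphi|^2$ has rank
$\le7$. So $D\ge\gamma'\ge0$ and $\mathrm{rk}\,D\le15$. Thus at least six pairs
$(i,j)$ minimize $n_i+n_j$, and they satisfy
$(e_i\wedge e_j)\lrcorner\varphi=0$.

If the least eigenvalue $n_1$ is simple, these are all the pairs $(1,j)$, and
$e_1\lrcorner\varphi=0$. Otherwise its eigenspace $A$ has dimension $\ge4$, and
$x\mapsto x\lrcorner\varphi$ maps $A$ into $\wedge^2A^\perp$, so it has a kernel.
In both cases $\varphi\in\wedge^3\C^6$. Then $\mathrm{rk}\,\gamma\le12$, a
contradiction. $\Box$

\subsection{Complex families}
The next definition and lemma apply to a composition of any size.

\begin{dof}\label{cxD}
A manifold $\cA$ of blocks is a {\bf complex family} if it has the following
properties, where $V_0\subset W$ is a generic block well and $v\in Q(V_0)$ is
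generic.
\begin{itemize}
\item[1)] The base points $v$ fill a complex manifold.
\item[2)] $V_0=\{w\in W\,|\,w*V\perp n\}$ for generic $n\in N_v$. Hence
$N_v^\perp=X'Y+XY'$.
\item[3)] The $J_v$ make $N_v^\perp$ a $C\!\ell^0(V_0)$-module.
\end{itemize}
\end{dof}

If the generic wells are block wells, their blocks form a complex family by
Proposition \ref{genP}.

\begin{lemma}\label{decL}
The tangent space of a complex family is $\m_0\oplus\m_X\oplus\m_Y$, where
$\m_0$ is $Sp(1)$-invariant, $\tau'=0$ on $\m_X$ and $\tau=0$ on $\m_Y$. The
blocks with given $X'$ form an open set of quaternion lines in the left module
$\hat Y=Y'+\m_YY'$. The spaces $\m_0X'$ and $\hat X=X'+\m_XX'$ are the same for
all these blocks. Moreover $N_v\perp(\m_0X')\hat Y$.
\end{lemma}
\pf For generic $n\in N_v$ and large $\lambda$ the vector $e=n+\lambda q$ has
$\ker S_e=V_0$. A tangent vector $\tau$ to the family of block wells satisfies
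$S_e(\tau w,\cdot)=-S_{\dot e}(w,\cdot)$, $w\in V_0$, for some $\dot e\perp q$.
So $\tau\mapsto\dot e$ embeds the tangent space into $N_v^\perp$. The map
$\tau\mapsto\tau v$ is injective, and multiplication by $i$ on its image
corresponds to $\pm J_v$. Hence the tangent space is a submodule. We divide by
the motions inside the block and obtain a $C\!\ell^0(V_0)$-module structure on
the tangent space $\m$ of $\cA$.

In $\HH_\C=\C(2)$ the proper base points of the block are
$(p,p')=(ab^t,b^\perp c^t)$, where $b^tb^\perp=0$. Each of them defines a complex
structure $I(a,b,c)$ on $\m$, for which $(\tau,\tau')\mapsto(\tau p,\tau'p')$ is
complex linear. It depends only on $(a,b,c)\in(\C P^1)^3$. On the quadric of a
block well, $b$ is arbitrary and $(a,c)$ runs through the graph of an isometry.
Since $C\!\ell^0_4=\HH\oplus\HH$, we have $\m=\m_0\oplus\m_1$, where on this
quadric $I|\m_0$ depends only on $b$ and $I|\m_1$ only on $(a,c)$.

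The differences $I(a,b,c)-I(a,b',c)$ have total image $\m_0$ and common kernel
$\m_1$. The graphs through a point span all directions. So $\m_0$, $\m_1$ and
$I|\m_0$ do not depend on $(a,c)$. This means that $\m_0$ is $Sp(1)$-invariant.

Let $\m_X,\m_Y\subset\m_1$ be defined by $\tau'=0$ and by $\tau=0$. On $\m_1$
the map $(\tau,\tau')\mapsto\tau(ab^t)$ is $I(a,c)$-linear for all $b$ and $c$.
So $I(a,c)-I(a,c')$ maps $\m_1$ into $\m_Y$. Similarly $I(a,c)-I(a',c)$ maps it
into $\m_X$. Thus $I$ is constant on the $\HH$-module $\m_1/(\m_X+\m_Y)$, which
must be zero.

By Lemma \ref{modL}, the fibres of $\cA\to Gr_4(X)$ have tangent space $\m_Y$.
They are quaternionic in the projective space of the largest left module, so (D)
applies. By the same lemma, $\m_0$ projects onto the largest $Sp(1)$-invariant
subspace of the tangent space of the image, and $\m_X$ onto its orthogonal
complement. So these projections depend only on $X'$.

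Finally, (T2) gives $N_v\perp(\m_0p)(\m_Yp')$. The space $\m_0p$ does not depend
on $b$. Varying $a$, and then $p'$, gives the last statement. $\Box$

\begin{prop}\label{cxP}
There is no family $\cA$ of blocks with properties {\rm1)} and {\rm2)} of
Definition {\rm\ref{cxD}} such that
\begin{itemize}
\item[a)] $\dim\cA\ge20$, $\nu(v)=3$, and the points $q$ of its block wells
depend on at least $24$ parameters,
\item[b)] for generic $n\in N_v$ we have $b_n\ne0$, the kernel composition is
even, $V_0$ is one of its generic wells, and its wells near $V_0$ are block
wells of $\cA$.
\end{itemize}
\end{prop}
\pf By Lemma \ref{famL}, $N_v^\perp=T\oplus M$, where $M=V_0*U_T^\perp$ has
dimension 0 or 4. A composition of size $[4,u,4]$ is a restriction of the
quaternion product. So $\cA$ is a complex family. By Proposition \ref{rigP} we
may assume $\m_Y\ne0$.

Suppose $\m_X\ne0$. Choose quaternion lines $\tilde X\perp X'$ in $\hat X$ and
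$\tilde Y\perp Y'$ in $\hat Y$. By Lemma \ref{decL} and analytic continuation,
$\hat X$ is a right module over $(X',\tilde Y)$ and $\hat Y$ is a left module
over $(\tilde X,Y')$. Lemma \ref{modL} gives
$\tilde X\tilde Y\perp X'Y+XY'$, so $\nu\ge4$. Hence $\m_X=0$.

Fix $X'$ and let $Y'$ vary in $\hat Y$. The space
$N'=(X'Y+(\m_0X')\hat Y)^\perp$ is constant and
$N_v\subset N'\subset T^\perp$. We claim that $N_v$ is constant. The derivatives
of a vector $n\in N_v$ satisfy $S_{\dot n}(v,\cdot)=-S_n(\dot v,\cdot)$. So
modulo $N_v$ they form a submodule of $M$. If it is nonzero, then
$N'=M\oplus N_v$ has dimension 7. Since $M\perp X'Y$, there is an $x\in X$ such
that the projection $\phi(y)$ of $xy$ to $N'=T^\perp$ is not zero on $Y'$. The
map $\phi$ is conformal on each of the lines $Y'$, because $T$ is a module. So
$|\phi|^2$ is an $Sp(1)$-invariant form on $\hat Y$, and its rank must be 4.
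Then $M=\phi(\hat Y)$ and $N_v$ are constant after all.

It follows that $\hat Y\subset Y_n$. Now apply Lemma \ref{decL} to the generic
wells of the kernel composition of $n$. Their blocks form a subfamily of $\cA$
which contains our blocks with fixed $X'$. For it $\m_X=0$, and
$X'+\m_0X'=X_n$ because the wells fill an open set. So its normal vectors kill
$\hat Y$. Hence $\hat Y$ lies in the surjective composition of Corollary
\ref{kerC}. As $\dim\hat Y\ge8$, this contradicts Lemma \ref{blockL}. $\Box$

\medskip
We call a base point {\bf regular} if $\nu=1$, and {\bf singular} otherwise.

\begin{thm}\label{evenT}
A composition of size $[16,16,31]$ is even, $XY=K$, and its generic wells have
dimension $2$. The pairs $(v,n)$, where $v$ is singular and proper, $n\in N_v$
and $\dim X_n=2$, form a set of dimension at most $30$.
\end{thm}
\pf By Proposition \ref{genP} the generic wells have dimension $k=1,2,4$ or 8,
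and $\dim XY>32-k$. So $k\ne1$. In Corollary \ref{kerC}, $k$ divides $f$ and
$2f-k$ is a power of 2, hence $f=k$.

Let $k=8$. The invariant forms $S_n$ on $V/W$ have the 8-dimensional submodule
$(X_W\oplus Y_W)/W$ in their kernel. The quotient is a sum of two irreducible
modules, so these forms span at most 3 dimensions. Then $\dim XY\le27$, contrary
to (C). The case $k=4$ is excluded by Proposition \ref{cxP}. So $k=2$ and $XY=K$.

The normal vectors of generic wells have $\dim X_n=2$ and form a manifold of
dimension 29. Its preimage is open in the irreducible variety $\mathcal N$. So
$\dim X_n=1$ never occurs, and the multiplicities $\mu=2f-f\circ f$ of
Proposition \ref{specP} are even.

On this open subset of $\mathcal N$ the base points of the kernel composition
are regular. So the vectors $n$ of the last statement depend on at most 28
parameters. For each of them $v$ depends on 2 real parameters. $\Box$

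\section{Singular base points}
Let $\cI$ be the set of pairs $(v,n)$, where $v$ is a proper base point and
$0\ne n\in N_v$. By (\ref{nu}) the level sets of $\nu$ are complex varieties. By
(T2) the regular base points have complex dimension $\le15$, so they contribute
a subset of $\cI$ of dimension $\le31$.

In this section we assume that the singular base points contribute a subset of
dimension $\ge31$, and we derive a contradiction.

\subsection{Reduction to two cases}
Write $\dim\cI=31+2\epsilon$. Let $\nu\ge3$ be least such that its level set
contributes a subset of this dimension. Choose a generic point $(v,n)$ of this
subset. Near it $\cI$ is open in a vector bundle over a complex manifold $\cS$,
which is locally invariant under $(p,p')\mapsto(p,\lambda p')$.

Let $W$ be the well of $v$ and $k=\dim W$. Let $t=\dim T$ be the dimension of
the family of points $q$ belonging to $\cS$, and $a=\dim_\C\cS\cap Q(W)$. Then
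\begin{equation}\label{dimE}
31+2\epsilon=t+2a+\nu .
\end{equation}
Let the kernel composition of $n$ have size $[f,f,l]$. Here $f\le14$. Its base
points near $v$ form the fibre of $\cI$ over $n$, so they lie in $\cS$. Let
$V_0=W\cap(X_n\oplus Y_n)$ be its well through $v$ and $k_0=\dim V_0$. Let
$T_0\subset T$ and $t_0$ be defined like $T$ and $t$ for this fibre. Note that
$\zeta\in T_0$.

The vectors $n$ depend on $31+2\epsilon-t_0-2(k_0-2)$ parameters. So (T1) gives
\begin{equation}\label{lE}
l\le t_0+2k_0-4-2\epsilon .
\end{equation}
Also $t_0\le2f-k_0$. If $k_0=2$, then $f=2$ by Corollary \ref{evenC}, contrary
to Theorem \ref{evenT}. So $k_0\ge4$. By Lemma \ref{famL}, $T$ and $T_0$ are
modules for $V_0$. Hence $k_0\le8$ and $t+2k\equiv0\pmod4$.

\begin{prop}\label{redP}
Either $t=8$, $k_0\ge6$ and $k\ge12$, or $t=16$ and $k=8$. If $k_0=6$, then
$\epsilon=0$ and $t+2k=32$. If $k_0=4$, then $V_0$ is a block well and
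$a=k-2$.
\end{prop}
\pf The wells $W$ vary smoothly with $q$, so $T\subset w*V$ for all
$0\ne w\in W$. Taking adjoints gives a composition of size $[k,t,32-k]$.
Moreover $t<32-k$, since generic wells have dimension 2.

The quadrics $Q(W)$ fill a set of real dimension $t+2k-4$. If its generic point
is regular, this is at most 30, and hence at most 28. Otherwise it is at most
$\dim\cI-3$. In both cases
\begin{equation}\label{upE}
t+2k\le32+2\epsilon .
\end{equation}

Now fix $q$. Then $n$ depends on $35+2\epsilon-t-2k_0$ parameters. The form
$\la n,w*u\ra$ on $W\times V/W$ has left kernel $V_0$ and a right kernel $U_n$ of
dimension $32-2k+k_0$. Differentiating $S_n(w_0,\cdot)=0$, $w_0\in V_0$, along
$\cI$ and evaluating on $W$ shows $U_T\subset U_n$. By (T1),
$\dim V_0*U_n\le t+2k_0-4-2\epsilon$. We split off $T$ and obtain a composition
of size
\begin{equation}\label{uE}
[k_0,\,u,\,2k_0-4-2\epsilon],\qquad u=32+k_0-t-2k\ge0 .
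\end{equation}

Let $k_0=6$. Then $u\equiv2\pmod4$, so $u>0$ and $\epsilon\le1$. By (\ref{upE}),
$u\ge6$. Now (A) gives $\epsilon=0$ and $u=6$. For $k_0=8$, (A) gives $u\le8$,
that is $t+2k\ge32$. In both cases 8 divides $t$, and $t=24$ is impossible. If
$t=16$, then $k\ge10$ is excluded by the size $[10,16,22]$ in Corollary
\ref{sizeC}.

Let $k_0=4$. If $t_0<2f-4$, then $l\le2f-4$ by (\ref{lE}), so that 4 is the least
dimension of a well of the kernel composition. Thus $V_0$ is a generic well of
it in any case. By Corollary \ref{kerC} and Lemma \ref{blockL} it is a block
well.

By (\ref{upE}) and (\ref{uE}), $t+2k=32+2\epsilon$. The pairs $([w],n')$ with
$n'\perp w*V$ form a vector bundle over $P(W)$ of total dimension $2k-2$. Our
pairs $([w_0],n)$ with fixed $q$ have the same dimension, so they are Zariski
dense. Hence every such $n'$ kills a subspace of $W$ of dimension $\ge4$. By
Lemma \ref{parL} all points of $Q(W)$ are singular. Since $t+2k-4=\dim\cI-3$, the
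generic one has $\nu=3$. By the minimality of $\nu$ we have $\nu=3$ on $\cS$, and
$a=k-2$.

So $T$ is a module for $W$, and $(k,t)=(4,24)$, $(6,24)$ or $(8,16)$. In the
first two cases Proposition \ref{cxP} gives a contradiction, once we know that
$V_0$ does not depend on $n\in N_v$. For $k=4$ this is clear. For $k=6$ the
composition $W\times U_T^\perp\to T^\perp$ has size $[6,2,7]$. The span of its
products has dimension $6+\mathrm{rk}(1+J^2)$ for a skew symmetric operator $J$
on $W$. This rank is even, so $J^2=-1$. Then $V_0$ is $J$-invariant, and it is
the complex span of the real plane of $v$. $\Box$

\medskip
For orthonormal vectors $w_i=(x_i,y_i)$ of a well, $x_iy_i=\zeta$ and
$x_iy_j=-x_jy_i$. The Gram form of the products $x_iy_j$ on $\wedge^2W$ is
$1+\Phi$, where $\Phi$ is a 4-form. A 4-plane is a block well if and only if
$\Phi=\pm1$ on it.

If $T\ni\zeta$ is a module for $W'$, then $J_{w_1+iw_2}\zeta=x_2y_1$. So
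$X_{W'}Y_{W'}$ lies in the submodule generated by $\zeta$. A 4-plane in $W'$ is a
block well if and only if $\zeta$ is an eigenvector of its volume element.

\subsection{Case $t=8$}
\begin{lemma}
The case $t=8$ does not occur.
\end{lemma}
\pf Put $X_0=X_{V_0}$ and $Y_0=Y_{V_0}$. Then $L=X_0Y_0=T$.

Let $k_0=8$. The $\C^*$-orbits of the points of $Q(V_0)$ show that the wells have
dimension $\ge12$ for an open set of unit vectors $\zeta\in L$. For these,
$b_\zeta$ has the singular value 1 at least four times on
$X_0^\perp\times Y_0^\perp$. The pairs $(\zeta,[x''])$ with $x''$ a corresponding
singular vector depend on at least 10 parameters. So for some $x''\perp X_0$ the
space $Y_1=\{y''\perp Y_0\,|\,x''y''\in L\}$ has dimension $\ge4$. The exchange
rule gives $X_0Y_1\subset x''Y_0$. Then $X_0\times(Y_0\oplus Y_1)$ contradicts
Lemma \ref{subL}, 1).

Let $k_0=6$, so that $k=12$. The space $w*V$ has dimension 20, so it is not a
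module for $V_0$. Hence $\nu\le9$, and $a\ge7$ by (\ref{dimE}).

Let $\m\subset Hom(V_0,W\ominus V_0)$ be the tangent space to the family of the
$V_0$ with fixed $q$. Then $a=4+\dim_\C\m v$. Identify $X_W$ and $Y_W$ with $W$.
Since $L=T$ is fixed, $\tau(x)y\equiv\tau(y)x$ modulo $L$ for $\tau\in\m$ and
$x,y\in V_0$. A generic isotropic vector has rank 4 on a 6-dimensional space of
spinors, so Lemma \ref{splitL} applies to $X_0\times Y_0\to L$. It gives
$h'(\tau x)=c(\tau)|x|^2$. The null space $R$ of $h'$ in $W\ominus V_0$ has
dimension $\le2$, because $(X_0+R)Y_0\subset L$.

If $R\ne0$, the form $h'\circ\tau$ has rank $<6$, so all $\tau$ map into $R$. If
$R=0$, we have a composition of size $[\dim\m,6,6]$, so $\dim\m\le2$. In both
cases $a\le6$, a contradiction. $\Box$

\subsection{Case $t=16$}
\begin{lemma}\label{eightL}
If $k_0\ge6$, then $\dim X_{V_0}Y_{V_0}=8$.
\end{lemma}
\pf This is clear if $t_0=8$. Let $t_0=16$, so that $f\ge12$.

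If $k_0=8$, then $V_0=W$ and $\dim W*U_T^\perp=15-\nu\le12$. By Corollary
\ref{sizeC}, $\nu=7$ and $\epsilon=2$. So (\ref{lE}) gives $l\le24$ for both
values of $k_0$, and $f=12$ by Corollary \ref{sizeC}.

If $k_0=8$, then $V_0$ is a generic well of the kernel composition. Corollary
\ref{kerC} gives the size $[12,12,16]$, contrary to (B).

If $k_0=6$, we split off $T_0$ from the hidden composition of the kernel
composition. What remains has size $[6,2,l-16]$. So a generic $n'\perp T_0$ in
$K_n$ kills a 4-plane in $V_0$, and every vector of $V_0$ is orthogonal to a limit
of such planes. The vectors $n'+\lambda\zeta$ with large $\lambda$ fill an open
subset of $K_n$, and this plane consists of the singular pairs for $\lambda$. By
Proposition \ref{specP} and Lemma \ref{blockL} it is a block well. So the Hodge
dual of $\Phi|V_0$ is a K\"ahler form, and the semidefinite form $1+\Phi$ has
rank 7. $\Box$

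\medskip
For $k_0=6$ the stabilizer of $\zeta$ in $Spin(V_0)$ is therefore $SU(3)$. The
complex planes are block wells, so every point of $Q(V_0)$ lies in a block well.

\begin{lemma}\label{twoL}
Near $v$ we have $\cS\cap Q(W)=Q(W_1)$ with $k_1=\dim W_1\ge7$. One of the
following holds.
\begin{itemize}
\item[a)] $L=X_{W_1}Y_{W_1}$ has dimension $8$.
\item[b)] $W_1=W$, $k_0\le6$, $T=S\oplus S$ and $\zeta=(\zeta_1,\zeta_2)$ with
nonzero orthogonal spinors $\zeta_i$.
\end{itemize}
\end{lemma}
\pf For $k_0=8$ we have a). For $k_0=4$ we have $W_1=W$. Let $k_0=6$. Then
$2a+\nu=15$, so $a=4,5$ or 6.

If $a=4$, then $N_v^\perp=w*V$ is a module for $V_0$. Let $w'\in W\ominus V_0$.
The $N_v^\perp$-component of multiplication by $w'$ anticommutes with the
Clifford generators. So the squared norm of its $N_v$-component is
$Spin(V_0)$-invariant. Its rank is divisible by 8 and at most 7, so it vanishes.
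Then $V_0=W$, a contradiction.

If $a=5$, let $\m$ be the tangent space to the family of the $V_0$ with fixed
$q$. Then $\m v$ is a complex line. The $2\times2$ minors of $\tau\mapsto\tau w$
are quadratic forms in $w$ of rank $\le4$ which vanish on $Q(V_0)$, so they are
zero. By Lemma \ref{famL}, $W_1=V_0+\m V_0$ has dimension 7. Since $\dim\m\ge2$,
the symmetry of second derivatives shows that $W_1$ is constant. If $a=6$, then
$W_1=W$.

So for $k_0\le6$ the space $W_1$ is spanned by block wells, and $T$ is a module
for it. Assume that $\zeta=(\zeta_1,\zeta_2)$ generates $T$, since otherwise a)
holds. If the two summands of $T$ are equivalent, we can arrange
$\zeta_1\perp\zeta_2$. If $k_1=7$, or if they are inequivalent, then
$\zeta_2=w_0\zeta_1$ for some $w_0\in W_1$. A volume element with eigenvector
$\zeta$ must then commute with $w_0$. So all block wells are orthogonal to $w_0$,
which is impossible. $\Box$

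\medskip
Put $Y_T=\{y\in Y\,|\,(0,y)\in U_T\}$. The product $X_{W_1}\times Y_T\to T$ is a
restriction of Clifford multiplication. A vector $(0,p'')$ tangent to $\cS$ at
$v$ has $p''\in(Y_T)_\C\cap\ker v$.

\begin{lemma}
Case {\rm a)} does not occur.
\end{lemma}
\pf The points $q'$ belonging to the $\C^*$-orbits through $Q(W_1)$ fill an open
subset of the 8-sphere of light rays in $L\oplus\R^2$. The well of $q'$ in
$X_{W_1}\oplus Y_{W_1}$ has dimension $\ge6$. It meets $W_1(q')$ in dimension
$\ge5$. As $5\circ5=8$, we get $L(q')=L$. So $v\mapsto L$ is a submersion $\pi$ of
$\cS$ onto a manifold of dimension 8. Its fibre $\cS_L$ is complex, because $L$
is $J_v$-invariant, and it has complex dimension $k_1+2$.

Each $v\in\cS_L$ induces a complex structure $I_v$ on the tangent space of the
base. For $v\in Q(W_1)$ this is $\pm J_v$ on $T/L$. So $v\mapsto I_v$ is an
immersion on $Q(W_1)$, which has complex codimension 4 in $\cS_L$.

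Apply Lemma \ref{famL} to $\cS_L$. The space $U=W_1+\m W_1$ has dimension $k_1+8$.
It contains $X_{W_1}\oplus Y_{W_1}$ by $\C^*$-invariance. A dimension count shows
that the tangent space of $\cS_L$ is given by the whole kernel of $B(v,\cdot)$ on
$U_\C$. Now $p$ has rank $\le4$ on $(Y_{W_1})_\C$. So the fibres of $v\mapsto[p]$
on $\cS_L$ have dimension $\ge3$, and likewise for $v\mapsto[p']$. Together they
span at least 5 complex dimensions.

Suppose that $\pi$ is constant on the fibres of both maps on $\cS$. These maps
are holomorphic, so $I_v$ is then constant along the fibres. This contradicts the
immersion property. So we may assume that, for generic $v$, some vector $(0,p'')$
is tangent to $\cS$ but not to $\cS_L$.

Write $U_T=U_L\oplus U_1$. The projection of $Y_T$ to $U_1$ meets $\ker v$, after
complexification, for generic $v\in Q(W_1)$. A real subspace of dimension $\le4$
does so only for a set of $v$ of dimension $\le2+(k_1-5)<k_1-2$. So the
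projection has dimension $\ge5$. Since $Y_{W_1}\subset Y_T\cap U_L$, this
contradicts Lemma \ref{subL}, 2). $\Box$

\begin{lemma}
Case {\rm b)} does not occur.
\end{lemma}
\pf The stabilizer of $\zeta$ is $SU(4)$, and the block wells in $W\cong\C^4$ are
the complex planes. So a generic $v\in\cS$ lies in exactly one block well. It is
contained in $V_0$, so the base points of its block near $v$ lie in $\cS$. As
$\dim_\C\cS=14$, these blocks form a manifold $\cA$ of dimension $28-8=20$.

If $\dim Y_T\ge11$, a generic isotropic vector of $(Y_T)_\C\subset(S'\oplus S')_\C$
has a nonisotropic first component, where $S'$ is the other semi spinor module.
This contradicts Lemma \ref{subL}, 1). So $Y_T=Y_W\oplus R$, where
$R\perp Y_W$ and $\dim R\le2$.

Both $Y_W$ and its complement in $U_T$ have the form
$\{(c_1w\zeta_1,c_2w\zeta_2)\,|\,w\in W\}$ with $c_1c_2\ne0$. We identify both
with $W$. Then $\ker v$ meets each of them in the plane $\ell(v)$ spanned by the
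components $v^{1,0}$ and $v^{0,1}$. The bivectors $v^{1,0}\wedge v^{0,1}$ span
$\mathfrak{su}(4)_\C$, and no nonzero real decomposable bivector is orthogonal to
$\mathfrak{su}(4)$. So $\dim\ell(v)\cap R^\perp=2-\dim R$ for generic $v$. As
$\ker v$ is maximal isotropic,
\[ \dim\,(Y_T)_\C\cap\ker v=\dim R+\dim\ell(v)\cap R^\perp=2 .\]

Thus the tangent vectors $(0,p'')$ of $\cS$ are exactly those inside the block.
The same holds for the vectors $(p'',0)$. The two planes which they span are
kernels of differentials of holomorphic maps, so they depend holomorphically on
$v$. Their sum is the $i$-eigenspace of an imaginary unit of the inner group.
Hence these eigenspaces form a complex manifold. This means that the tangent
spaces of $\cA$ are $Sp(1)$-invariant, contrary to Proposition \ref{rigP}. $\Box$

\begin{thm}\label{singThm}
Every irreducible variety $\cS$ of singular base points, proper or not, satisfies
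$2\dim_\C\cS+\nu\le29$, where $\nu$ is the generic value on $\cS$.
\end{thm}
\pf For proper base points we have excluded all cases, and the left side is odd.
In particular $\dim\cI=31$. If $\dim X_n=f>0$, the improper base points with
$n\in N_v$ depend on $2f-4$ real parameters. The proper ones depend on at least
$2f-2$, because the kernel composition is even. So the improper pairs $(v,n)$
form a set of dimension $\le29$. $\Box$

\section{Complete solution}
The determinant of $S_e$, $e=(z,\alpha,\beta)\in E_\C$, is a constant multiple of
$\det(\alpha\beta-b_zb_z^t)$. By Theorem \ref{evenT} it is a square $P^2$. Let
$\Sigma=\{P=0\}$, a cone of dimension 32. The real points $(z,\sigma,\sigma)$, with
$\sigma$ a singular value of $b_z$, and their rescalings
$(z,\lambda\sigma,\sigma/\lambda)$ are Zariski dense in $\Sigma$.

\begin{lemma}\label{finL}
At a generic point $e$ of a component of $\Sigma$, or of a divisor in $\Sigma$,
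the kernel of $S_e$ contains only finitely many base points. In the first case
the kernel is a plane with two regular base points, and so $P$ is reduced.
\end{lemma}
\pf A base point $v$ lies in $\ker S_e$ if and only if $e\perp L_v$. By
(\ref{nu}) the pairs $(v,e)$ over a variety $\cS$ with constant $\nu$ have
dimension $\dim\cS+(33+\nu)/2$. By Theorem \ref{singThm} this is at most 31,
unless $\cS$ is a 15-dimensional variety of regular base points. In that case it
is 32.

A generic point of such a variety has a well of dimension 2. Otherwise Lemma
\ref{famL} would give $30=t+2k-4\equiv0\pmod4$. So the fibre over $e=q$ is
finite, and these pairs map generically finitely to $\Sigma$. The first statement
follows. For the second, note that at a generic real point the kernel lies in a
well by Proposition \ref{specP}. $\Box$

\medskip
For regular $v$ the space $L_v$ is maximal isotropic in $E_\C\cong\C^{33}$. A
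volume element of $E_\C$ singles out one of the two unit vectors $n_v$ of
$L_v^\perp/L_v$. For $e\perp L_v$ put $d(v,e)=\la e,n_v\ra$. Then
$d^2=\la e,e\ra$.

If $e$ is real, then $d(\bar v,e)=-d(v,e)$. Indeed, a conjugation of the complex
structure $J_v$ on $N_v^\perp\cong\C^{15}$ extends to an isometry of $E$ of
determinant $-1$ which fixes $e$ and maps $L_v$ to $L_{\bar v}$. So for generic
$e\in\Sigma$ the rule $\theta v=d(v,e)v$ defines an endomorphism $\theta$ of the
plane $\ker S_e$. It is skew symmetric for the conformal structure given by the
two base points, and $\theta^2=\la e,e\ra$.

\begin{prop}\label{linP}
There is an endomorphism $\Theta(e)$ of $V_\C$, linear in $e$, which restricts to
$\theta$ on $\ker S_e$ for generic $e\in\Sigma$.
\end{prop}
\pf We use the cokernel $\cE$ of the linear matrix $S_e$, as in the theory of
determinantal hypersurfaces \cite{B}. It is a graded Cohen--Macaulay module on
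$\Sigma$, generated by $V_\C^*$, and it carries the symmetric form $PS_e^{-1}$.
The transpose $\theta^*$ is a rational skew symmetric endomorphism of $\cE$ of
degree 1. We have to show that it preserves $\cE$. It suffices to check this at a
generic point of each divisor in $\Sigma$.

Restrict to a 2-dimensional slice in $E_\C$ transversal to the divisor. Split off
the invertible part of $S_e$. There remains a symmetric matrix $S_0$ of size
$\rho\ge2$ which vanishes at the origin. By (T1) its linear part is a pencil of
quadrics which cuts out the base points in the kernel. By Lemma \ref{finL} their
number is finite, so $\rho\le3$.

Let $\rho=2$. Then $S_0=PM$ with $M$ invertible. The pencil is not zero, so the
curve $P=0$ is smooth, and $\cE$ is free on it with a unimodular form. A skew
symmetric endomorphism with regular square is then regular.

Let $\rho=3$. Then $P$ vanishes to order $\ge2$, and the adjugate of $S_0$ is $PM$
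for a symmetric matrix $M$. If $M(0)=0$, all members of the pencil have rank
$\le1$, and there is a line of base points. So $M(0)\ne0$. Splitting off a unit
from $M$ gives $S_0\cong(P)\oplus S_1$, where $\det S_1$ is $P$ up to a unit. The
linear part of $S_1$ is a pencil of binary forms without common zero. So
$S_0\cong\mathrm{diag}(\xi\eta,\xi,\eta)$ in suitable local coordinates, with
$P=\xi\eta$.

Let $\varepsilon_0,\varepsilon_1,\varepsilon_2$ be the corresponding generators of
$\cE$. On the branch $\xi=0$ the form is $\mathrm{diag}(1,\eta)$. There
$\theta^*\varepsilon_0=u\varepsilon_1$ and
$\theta^*\varepsilon_1=-u\eta\varepsilon_0$. Since $u^2\eta$ is regular, so is
$u$. Both $\varepsilon_1$ and $\eta\varepsilon_0$ vanish on the other branch. The
same argument applies to that branch, so $\theta^*$ preserves $\cE$. $\Box$

\begin{thm}
There is no composition of size $[16,16,31]$. A product of two sums of $16$
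squares is a sum of $N$ squares of real bilinear forms if and only if $N\ge32$.
\end{thm}
\pf Give $p,p',z,\alpha,\beta$ the weights $1,-1,0,2,-2$. The function $d$ has
weight 0. The terms of weight 1 in the $X$-component of $\Theta(e)v=d(v,e)v$ give
\[ \omega_1(z)p+\alpha\,\omega_2p'=d(v,e)p , \]
where $\omega_1$ is linear in $z$ and $\omega_2$ is constant. On $\ker S_e$ we
have $\alpha p'=b_z^tp$. So $C(z)=i(\omega_1(z)+\omega_2b_z^t)$ is linear in $z$
and satisfies $C(z)p=i\,d(v,e)p$.

Let $z$ be real and generic. Then $X$ is the orthogonal sum of the eight singular
planes of $b_z$. On the plane with singular value $\sigma$ the isotropic vectors
$p$ and $\bar p$ are eigenvectors of $C(z)$, with the opposite eigenvalues
$\pm i(|z|^2-\sigma^2)^{1/2}$. Hence $C(z)$ is real and
\[ |b_z^tx|^2+|C(z)x|^2=|z|^2|x|^2 .\]
So $(x,z)\mapsto(b_z^tx,C(z)x)$ is a composition of size $[16,31,32]$. This
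contradicts Corollary \ref{sizeC}. The identity with 32 squares was given in the
introduction. $\Box$

\medskip\noindent
{\bf Remark 1:} By Tarski's principle the theorem holds over every formally real
field. The identity for $\HH^4$ in the introduction shows that 30 positive squares
suffice as soon as one negative square is allowed.

\end{document}
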